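\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gen}{\mathsf{Gen}}
\newcommand{\td}{\operatorname{td}}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Newt}{\operatorname{Newt}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\p}{\mathbf{p}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Unconditional Derandomization for Subquadratic Algebraic Formulas}
\author{Claude}
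\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct hitting sets of subexponential size for algebraic formulas, with no hardness assumption and no restriction on depth or multilinearity. The following holds over every field.
\begin{quote}
For $n\le s$, there is an explicit hitting set of size $2^{O(\sqrt{s}\log s)}$ for the $n$-variate polynomials computed by formulas of size $s$.
\end{quote}
Hence formulas of size $n^{2-\epsilon}$ have a deterministic subexponential time identity test. To our knowledge, no such test was available even for formulas that read each variable five times. The range matches Kalorkoti's quadratic lower bound. The same generator gives hitting sets of size $2^{O(s^{2/3}\log s)}$ for algebraic branching programs and symbolic determinants. The proof takes the reconstruction argument of Guo, Kumar, Saptharishi and Solomon, and replaces their hard polynomial by a generic one whose hardness is measured by transcendence degree.

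\medskip
By a separate argument, we also match the Baur--Strassen lower bound for general circuits.
\begin{quote}
In characteristic zero, there is an explicit hitting set of size $2^{O(n+s)}$ for the $n$-variate polynomials, of any degree, computed with $s$ multiplications.
\end{quote}
\end{abstract}

\section{Introduction}

Polynomial identity testing (PIT) asks whether a given algebraic computation produces the zero polynomial. Evaluation at a random point solves it, and the main route to a deterministic solution goes through lower bounds: a sufficiently hard explicit polynomial can stand in for the randomness.

For the general models of computation we do have lower bounds, although they are modest. Formulas need quadratic size for some explicit polynomials~\cite{Kal85,CKSV22}, and circuits need $\Omega(n\log d)$ multiplications to compute $x_1^d+\cdots+x_n^d$~\cite{BS83}. One would expect non-trivial identity tests for formulas and circuits below these sizes. The known hardness-randomness theorems lose too much to provide them. In this paper we construct such tests, in the following black-box form.

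\begin{definition}[Hitting sets and generators]
Let $\mathcal C\subseteq\F[x_1,\dots,x_n]$. A set of points is a \emph{hitting set} for $\mathcal C$ if every nonzero $f\in\mathcal C$ is nonzero at one of them. A polynomial map $G:\F^r\to\F^n$ is a \emph{hitting-set generator} (HSG) for $\mathcal C$, of \emph{seed length} $r$, if $f\circ G\neq0$ for every nonzero $f\in\mathcal C$.

A hitting set is \emph{explicit} if it can be listed in time polynomial in $n$ and its size. A generator is \emph{explicit} if it can be evaluated in time polynomial in $n$, its degree and the length of its input. Over small fields, we allow points from an extension field.
\end{definition}

\paragraph{Measures of size:}
Field constants are free throughout. A \emph{formula} is a binary tree with gates $+,-,\times,\div$ that never divides by the zero function, and its size is the number of leaves labelled by variables. We consider only formulas whose output is a polynomial. An \emph{algebraic branching program} (ABP) is a directed acyclic graph with affine forms on its edges. It computes the sum, over source-to-sink paths, of the products of the labels. Its size is the total number of occurrences of variables in the labels. The size of a \emph{symbolic determinant} $\det(A_0+\sum_i x_iA_i)$ is $\sum_{i\ge1}\rank A_i$, whatever the dimension of the matrices.

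\subsection{Prior constructions of hitting sets}

\paragraph{Hitting sets for restricted models:}
Unconditional results for formulas have needed some structural restriction. Constant-depth formulas have subexponential hitting sets in characteristic zero~\cite{LST21,AF22}. Without a depth bound, most work concerns \emph{read-$k$} formulas, in which each variable labels at most $k$ leaves. Read-once formulas have polynomial size hitting sets~\cite{SV15,MV18}, and multilinear read-$k$ formulas have quasipolynomial ones for constant $k$~\cite{AMV15}. Without multilinearity, the strongest result is the recent one of Kaplan and Shpilka~\cite{KS26} for $k=4$. As they point out, no subexponential algorithm was known for that case before. For symbolic determinants, quasipolynomial hitting sets are known when every $A_i$, $i\geq 1$, has rank one~\cite{GT20}. For unrestricted formulas of linear size, we know of no published test, black-box or white-box, that runs in time $2^{o(n)}$.

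\paragraph{Generators from hardness:}
Kabanets and Impagliazzo~\cite{KI04} obtain subexponential PIT from superpolynomial circuit lower bounds. The closure theorems of~\cite{BKRRSS25} extend this to formulas and ABPs. Guo, Kumar, Saptharishi and Solomon~\cite{GKSS19} obtain polynomial time PIT from a hard polynomial in constantly many variables. Their generator outputs Taylor coefficients of that polynomial. The lower bounds we have do not meet the hypotheses of these theorems.

The Boolean situation is better. Impagliazzo, Meka and Zuckerman~\cite{IMZ19} fool Boolean formulas of size $s$ over the full binary basis with seed length $s^{1/2+o(1)}$, matching Nechiporuk's bound~\cite{Nec66}. This suggests the following question.

\begin{question}\label{q:formulas}
Do $n$-variate algebraic formulas of size $O(n)$ have explicit hitting sets of size $2^{o(n)}$? Can such hitting sets be constructed for every size $n^{2-\epsilon}$?
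\end{question}

\paragraph{Generators for small circuits:}
Andrews~\cite{And22} gave an unconditional HSG of seed length $O(\sqrt{ns})$ for circuits with $s$ multiplication gates. It is non-trivial when $s$ is a small fraction of $n$. He reaches size $n^{1+\delta}$ if the matrix multiplication exponent exceeds $2$, and he leaves open whether the unconditional range can be extended to that of the Baur--Strassen bound.

\begin{question}[\cite{And22}]\label{q:circuits}
Is there an explicit generator of non-trivial seed length for circuits with $O(n\log n)$ multiplication gates?
\end{question}

\subsection{Our Results}

Our main theorem answers Question~\ref{q:formulas}.

\begin{theorem}[Main theorem]\label{thm:formulas}
Let $\F$ be any field and let $s\ge n\ge2$. The $n$-variate polynomials computed by formulas of size at most $s$ have an explicit HSG of seed length $16\lceil\sqrt s\rceil+2$ and degree $\poly(s)$. They have an explicit hitting set of size $2^{O(\sqrt s\log s)}$.
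\end{theorem}

In particular, read-$k$ formulas have hitting sets of size $2^{O(\sqrt{kn}\log (kn))}$, which is subexponential for every $k\le n^{1-\epsilon}$. With other parameters, the same construction handles stronger models.

\begin{theorem}[Branching programs and determinants]\label{thm:det}
Let $\F$ be any field and let $s\ge n\ge 2$. The $n$-variate polynomials computed by ABPs or symbolic determinants of size at most $s$ have an explicit HSG of seed length $9\lceil s^{1/3}\rceil^2+3$ and degree $\poly(s)$. They have an explicit hitting set of size $2^{O(s^{2/3}\log s)}$.
\end{theorem}

Both theorems also hold for the \emph{border} of these classes. Here $f$ is in the border if a computation of the given size over $\F(\varepsilon)$ produces $f+\varepsilon g$ for some $g\in\F[\varepsilon,\x]$.

The exponents $1/2$ and $2/3$ are tied to lower bounds, by the argument of Heintz and Schnorr~\cite{HS80}. Suppose there is an explicit hitting set of size at most $2^{s^c}$ for a constant $0<c<1$, and let $m=\lfloor s^c\rfloor+1$. Linear algebra finds, in time $2^{O(m)}$, a nonzero multilinear polynomial in $x_1,\dots,x_m$ that vanishes on it. This polynomial needs size $\Omega(m^{1/c})$. The best published bounds that we know for explicit multilinear polynomials have exponent $2$ for formulas~\cite{Kal85,CKSV22} and $3/2$ for our measure on determinants~\cite{Nec66,HJ25}. A smaller exponent in either theorem would improve on them.

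\subsection*{A counterpart for general circuits}

The next theorem answers Question~\ref{q:circuits}. Additions and multiplications by constants are free, and the degree of the polynomial is unrestricted.

\begin{theorem}[General circuits]\label{thm:circuits}
Let $\F$ have characteristic zero. For every integer $q\ge2$, the $n$-variate polynomials computed by division-free circuits with at most $s$ multiplication gates have an explicit HSG of seed length $2\lceil (18s+2n+6)/\log_2q\rceil$ and degree $\poly(n,s,q)$. They have an explicit hitting set of size $2^{O(n+s)}$.
\end{theorem}

With $q=n$, the seed length is $o(n)$ whenever $s=o(n\log n)$. For $s=O(n\log n)$, taking $q$ to be a large power of $n$ gives seed length $\epsilon n$, for any fixed $\epsilon>0$, with polynomial degree. For individual degree $d\to\infty$, the hitting set has size $d^{o(n)}$ whenever $s=o(n\log d)$, as against $(d+1)^n$ for the grid.

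\subsection{An overview of the proof}

Theorems~\ref{thm:formulas} and~\ref{thm:det} come from one generator. It evaluates a univariate polynomial along a few geometric progressions.

\begin{definition}[The generator]\label{def:gen}
Let $\ell\ge2$ and $B\ge1$. Fix $\gamma\in\F^*$ of multiplicative order at least $\ell$, and distinct $\beta_1,\dots,\beta_n\in\F$. Let $\Lambda_i$ be the univariate polynomial of degree less than $n$ with $\Lambda_i(\beta_c)=1$ for $c\le i$ and $\Lambda_i(\beta_c)=0$ for $c>i$. The seed consists of the variables $\p=(p_0,\dots,p_{\ell-1})$, $y_1,\dots,y_B$ and $z_1,\dots,z_B$. Put
\[
P(Z)=\sum_{h=0}^{\ell-1}p_hZ^h,\qquad \tau_i=\sum_{j=1}^Bz_j\Lambda_i(y_j),\qquad
\Gen_{\ell,B}=\big(P(\gamma\tau_1),P(\gamma^2\tau_2),\dots,P(\gamma^n\tau_n)\big).
\]
\end{definition}

The seed length is $\ell+2B$ and the degree is at most $\ell n$. The variables $y_j$ are selectors in the style of Shpilka and Volkovich~\cite{SV15}. They let us cut $[n]$ into any $B$ intervals and give each interval its own variable $t$ as the value of $\tau_i$. The analysis uses only one property of the polynomial being tested.

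\begin{definition}[Kalorkoti's measure~\cite{Kal85}]
For $f\in\F[\x]$ and $S\subseteq[n]$, write $f=\sum_{e}c_e\,\x_S^{e}$, where the $c_e$ are polynomials in the variables outside $S$. Then $\td_S(f)$ is the transcendence degree over $\F$ of the field generated by the $c_e$.
\end{definition}

\begin{theorem}[$\Gen_{\ell,B}$ is an HSG]\label{thm:main}
Let $f\in\F[x_1,\dots,x_n]$ be nonzero. Suppose $[n]$ has a partition into at most $B$ intervals, such that each interval $I$ is a singleton or satisfies $|I|+\td_I(f)\le\ell$. Then $f\circ\Gen_{\ell,B}\ne0$.
\end{theorem}

\paragraph{Reconstruction from a relation:}
We start from the key idea of~\cite{GKSS19}. Suppose a nonzero polynomial $Q$ vanishes on consecutive Taylor coefficients $P(t),P'(t),P''(t)/2,\dots$ of a univariate $P$. This is a differential equation for $P$, and it can be used repeatedly to obtain each coefficient from the earlier ones. So $P$ is determined by $Q$ and some initial values. In~\cite{GKSS19} this gives a small circuit for $P$, which was assumed not to exist.

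\paragraph{A polynomial that is unconditionally hard:}
We make the $\ell$ coefficients of $P$ part of the seed. Then $P$ is hard in a sense that needs no assumption: it cannot be determined algebraically by fewer than $\ell$ quantities. The price is that one expansion can supply only $\ell$ outputs. We therefore expand the same $P$ at $B$ independent points, one for each interval.

A hybrid argument now finds an interval $I$ and an equation $Q$ in $|I|$ consecutive outputs. The obstacle is that $Q$ depends on $P$, through the values given to the other intervals. Kalorkoti's measure bounds this dependence by $\td_I(f)$ quantities. Reconstruction needs only $|I|-1$ more, so $\ell\le\td_I(f)+|I|-1$. For a formula of size $s$, we can choose $O(\sqrt s)$ intervals, each a singleton or with $|I|+\td_I(f)=O(\sqrt s)$. Hence $\ell=O(\sqrt s)$ gives a contradiction.

To cover all characteristics, we use the values $P(t),P(\gamma t),P(\gamma^2t),\dots$ in place of derivatives. Remark~\ref{rem:taylor} gives the version with Taylor coefficients.

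\paragraph{Relation to Boolean generators and rank extractors:}
The plan of reusing one source for many blocks, because the restricted computation has a short description, is that of~\cite{IMZ19} and goes back to Nisan and Zuckerman~\cite{NZ96}. Transcendence degree as a substitute for entropy comes from Dvir, Gabizon and Wigderson~\cite{DGW09}. Predicting the next value along a geometric progression appears in Shaltiel and Umans~\cite{SU05}, and such progressions define the folded codes of Guruswami and Rudra~\cite{GR08}. Our reconstruction lemma is a nonlinear form of the rank condensing property of folded evaluations~\cite{FS12,GK16}. Differential equations were recently used in a different way by Bhardwaj et al.~\cite{BLMSSS26}, who obtain polynomial size hitting sets for sums of powers of linear forms and for noncommutative ABPs.

\paragraph{The proof of Theorem~\ref{thm:circuits}:}
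This proof does not use $\Gen_{\ell,B}$. We show that the Newton polytope of a small circuit has only $2^{O(n+s)}$ vertices, despite cancellations. Each vertex gives an asymptotic critical value of a logarithmic derivative of $f$. We count these values by a degree bound, in the spirit of Jelonek and Kurdyka~\cite{JK03}. One vertex is then isolated by the weights commonly used for sparse polynomials (see~\cite{KS01}).

\section{Notation and preliminaries}

\begin{itemize}
\item We write $[n]=\{1,\dots,n\}$. For $S\subseteq[n]$, $\x_S$ denotes the variables indexed by $S$, and $\x_{\bar S}$ denotes the others.
\item For fields $K\subseteq L$, $\trdeg_KL$ is the transcendence degree. It is additive in towers.
\item Extending the field changes neither whether $f\circ G$ is zero nor the validity of a size bound. So in the proofs we take $\F$ to be algebraically closed.
\item The Newton polytope $\Newt(f)$ is the convex hull of the exponent vectors of the monomials of $f$.
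\end{itemize}

\subsection{PIT preliminaries}

\begin{fact}\label{fact:grid}
A nonzero $r$-variate polynomial of individual degree at most $d$ is nonzero at some point of $A^r$, for every set $A$ of more than $d$ field elements.
\end{fact}

\begin{fact}\label{fact:special}
Let $c_1,\dots,c_m\in\F[\x]$, and let $\phi$ be an $\F$-algebra homomorphism from $\F[\x]$ to a field. Then $\trdeg_\F\F(\phi(c_1),\dots,\phi(c_m))\le\trdeg_\F\F(c_1,\dots,c_m)$.
\end{fact}

The second fact holds because every polynomial relation among the $c_i$ is also satisfied by their images.

\subsection{Kalorkoti's measure}

The next two lemmas are the upper bounds behind the lower bounds of~\cite{Kal85} and~\cite{Nec66,HJ25}. We prove them in the form we need.

\begin{lemma}[Formulas]\label{lem:kal}
Suppose a formula computes the polynomial $f$ and has $m$ leaves labelled by variables of $\x_S$. Then $\td_S(f)\le8m+1$. If the formula has size $s$, then $\deg f\le s$.
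\end{lemma}

\begin{proof}
If $m=0$, then $f$ is its own only coefficient and $\td_S(f)\le1$. Assume $m\ge1$ and let $L=\F(\x_{\bar S})$. We claim that every gate $v$ with $m_v\ge1$ such leaves below it has value
\[
\frac{ah+b}{ch+d},\qquad a,b,c,d\in L,\quad h\in K_v(\x_S),\quad ch+d\neq0,
\]
where $K_v\subseteq L$ is a field generated over $\F$ by at most $8(m_v-1)$ elements.

At a leaf, take $K_v=\F$ and let $h$ be the variable. If only one child of $v$ has such leaves below it, the other child has a value in $L$. The gate then changes only $a,b,c,d$, and we keep $h$ and the field. If both children $v',v''$ have such leaves, let $K_v$ be generated by $K_{v'}$, $K_{v''}$ and the eight coefficients of the two children. Let $h$ be the value of $v$. The number of generators is at most $8(m_{v'}-1)+8(m_{v''}-1)+8=8(m_v-1)$. This proves the claim.

At the root, adjoining $a,b,c,d$ gives a field $K\subseteq L$ with at most $8m$ generators such that $f\in K(\x_S)$. Write $fg_1=g_2$ with $g_1,g_2\in K[\x_S]$ and $g_1\neq0$. Applying a $K$-linear projection $L\to K$ to all coefficients gives $f'\in K[\x_S]$ with $f'g_1=g_2$. So $f=f'$ has its coefficients in $K$, and $\td_S(f)\le 8m$.

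Finally, by induction, every gate computes a ratio of two polynomials whose degrees are at most the number of variable leaves below it. This gives $\deg f\le s$.
\end{proof}

\begin{lemma}[Determinants]\label{lem:det}
Let $f=\det(A_0+\sum_ix_iA_i)$ be nonzero, over an infinite field $\F$, and let $\rho=\sum_{i\in S}\rank A_i$. Then $\td_S(f)\le\rho^2+1$, and $f$ has degree at most $\rho$ in $\x_S$. Moreover, a polynomial with an ABP of size $s$ has a symbolic determinant of size at most $s$.
\end{lemma}

\begin{proof}
Choose $a\in\F^S$ with $f(a,\x_{\bar S})\ne0$. Let $N$ be the matrix $A_0+\sum_ix_iA_i$ at $\x_S=a$, which is invertible over $\F(\x_{\bar S})$. Rank factorizations of the $A_i$ give $\sum_{i\in S}(x_i-a_i)A_i=UXV$. Here $U,V$ have entries in $\F$, and $X$ is the $\rho\times\rho$ diagonal matrix in which $x_i-a_i$ appears $\rank A_i$ times. Then
\[
f=\det(N+UXV)=\det N\cdot\det\big(I_\rho+X\,VN^{-1}U\big).
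\]
The degree bound follows. All coefficients of $f$ lie in the field generated by $\det N$ and the $\rho^2$ entries of $VN^{-1}U$.

Now let $A$ be the weighted adjacency matrix of an ABP. It is nilpotent, so $\det(I-A)=1$ and the ABP computes an entry of $(I-A)^{-1}$. By Cramer's rule, this entry is a minor of $I-A$ up to sign. Each occurrence of a variable contributes at most one to the rank of its coefficient matrix.
\end{proof}

\begin{lemma}[Borders]\label{lem:border}
Let $f\in\F[\x]$ and $g\in\F[\varepsilon,\x]$. Then $\td_S(f)\le\td_S(f+\varepsilon g)$, where the right side is taken over $\F(\varepsilon)$. Also, $\deg f\le\deg_\x(f+\varepsilon g)$.
\end{lemma}

\begin{proof}
Take a nonzero relation over $\F(\varepsilon)$ among some coefficients of $f+\varepsilon g$. Scale it so that its coefficients lie in $\F[\varepsilon]$ and are not all divisible by $\varepsilon$. Setting $\varepsilon=0$ gives a nonzero relation among the corresponding coefficients of $f$. The degree bound is clear.
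\end{proof}

\subsection{Tools for general circuits}

The following standard results are used only in Section~\ref{sec:circuits}. A \emph{nonscalar} operation is a multiplication or division other than scaling by a constant.

\begin{fact}[Baur--Strassen~\cite{BS83}]\label{fact:bs}
If a rational function can be computed with $M$ nonscalar operations, then it and all its first partial derivatives can be computed together with $3M$.
\end{fact}

\begin{fact}[Degree bound~\cite{Str73}; see {\cite[Chapter 8]{BCS97}}]\label{fact:deg}
Suppose a rational map over an algebraically closed field is computed with $M$ nonscalar operations. Then its graph, and hence the Zariski closure $Y$ of its image, has degree at most $2^M$. By B\'ezout's inequality, a line not contained in $Y$ meets $Y$ in at most $2^M$ points.
\end{fact}

\begin{fact}[Curve selection; see {\cite[Chapter 20]{BCS97}}]\label{fact:curve}
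Let $U$ be an irreducible affine variety over an algebraically closed field $K$, and let $\Psi:U\to K^m$ be a morphism. For every $v$ in the Zariski closure of $\Psi(U)$, there is a point $\xi$ of $U$ with coordinates in $K((t))$ such that $\Psi(\xi)=v+O(t)$.
\end{fact}

\section{The Main Theorem}

We first prove Theorem~\ref{thm:main}. Let $I_1,\dots,I_{B'}$, with $B'\le B$, be the given intervals from left to right, and let $a_j=\min I_j$.

\paragraph{Selecting the partition:}
Let $t_1,\dots,t_{B'}$ be new variables, and let $t_0=0$. Substitute $y_j=\beta_{a_j}$ and $z_j=t_j-t_{j-1}$ for $j\le B'$, and $y_j=z_j=0$ for $j>B'$. For $i\in I_j$, the sum defining $\tau_i$ telescopes to $t_j$. It therefore suffices to show that $f$ remains nonzero under the substitution
\begin{equation}\label{eq:sub}
x_i\mapsto P(\gamma^it_j)\qquad(i\in I_j,\ 1\le j\le B').
\end{equation}

\paragraph{Finding an equation:}
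Suppose it does not. Let $f_j$ be obtained from $f$ by applying~\eqref{eq:sub} to the first $j$ intervals only. Since $f_0\ne0$ and $f_{B'}=0$, there is a $j$ with $f_{j-1}\ne0$ and $f_j=0$. Put $I=I_j$, $b=|I|$ and $t=\gamma^{a_j}t_j$, and let
\[
L=\F\big(\p,\ t_1,\dots,t_{j-1},\ (x_i)_{i>\max I}\big).
\]
Then $t$ is transcendental over $L$, and $P\in L[Z]$. Regard $f_{j-1}$ as a nonzero polynomial $Q\in L[\x_I]$. The identity $f_j=0$ reads
\begin{equation}\label{eq:rel}
Q\big(P(t),P(\gamma t),\dots,P(\gamma^{b-1}t)\big)=0 .
\end{equation}
If $b=1$, this is impossible, because $P(t)$ is a nonconstant element of $L[t]$. So $b+\td_I(f)\le\ell$.

Let $K\subseteq L$ be the field generated over $\F$ by the coefficients of $Q$. They are obtained by a substitution from the coefficients of $f$ with respect to $\x_I$. By Fact~\ref{fact:special},
\begin{equation}\label{eq:K}
\trdeg_\F K\le\td_I(f).
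\end{equation}

\paragraph{The reconstruction:}
The next lemma says that an equation such as~\eqref{eq:rel} leaves $P$ few degrees of freedom.

\begin{lemma}\label{lem:recon}
Let $K\subseteq L$ be fields, and let $\gamma\in K^*$ have order at least $\ell$. Let $P=\sum_{h<\ell}p_hZ^h\in L[Z]$, and let $t$ be transcendental over $L$. If~\eqref{eq:rel} holds for a nonzero $b$-variate polynomial $Q$ with coefficients in $K$, then
\[
\trdeg_KK(p_0,\dots,p_{\ell-1})\le b-1 .
\]
\end{lemma}

We prove the lemma in the next subsection. In our setting the $p_h$ are algebraically independent over $\F$. Together with~\eqref{eq:K}, the lemma gives
\[
\ell\le\trdeg_\F K(\p)=\trdeg_\F K+\trdeg_KK(\p)\le\td_I(f)+b-1\le\ell-1 .
\]
This contradiction proves Theorem~\ref{thm:main}. \qed

\subsection{Proof of Lemma~\ref{lem:recon}}

Write $u_i=P(\gamma^it)$ for $i\ge0$. Let $\sigma$ be the automorphism of $L(t)$ that fixes $L$ and sends $t$ to $\gamma t$. It fixes $K$, and $\sigma(u_i)=u_{i+1}$.

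Let $m$ be the least index for which $u_0,\dots,u_m$ are algebraically dependent over $K$. By~\eqref{eq:rel}, $m\le b-1$. By minimality, $u_m$ is algebraic over $E=K(u_0,\dots,u_{m-1})$, where $E=K$ if $m=0$. Applying $\sigma^i$ shows that
\[
u_{m+i}\ \text{ is algebraic over }\ K(u_i,\dots,u_{m+i-1})\qquad\text{for every }i\ge0 .
\]
By induction on $i$, every $u_i$ is algebraic over $E$.

The points $t,\gamma t,\dots,\gamma^{\ell-1}t$ are distinct. Interpolation at these points shows that each $p_h$ lies in $K(t,u_0,\dots,u_{\ell-1})$, so it is algebraic over $E(t)$. Hence
\[
\trdeg_KK(t,p_0,\dots,p_{\ell-1})\le\trdeg_KE(t)\le m+1 .
\]
The element $t$ is transcendental over $K(p_0,\dots,p_{\ell-1})\subseteq L$. Removing it lowers the left side by one, which gives the bound $m\le b-1$. \qed

\begin{remark}[Taylor coefficients]\label{rem:taylor}
In characteristic zero, the lemma also holds with $u_i=P^{(i)}(t)$. Up to scaling, these are the outputs of the generator of~\cite{GKSS19} for a univariate $P$. Define $m$ as above, and take a nonzero relation $R(u_0,\dots,u_m)=0$ over $K$ of least degree in its last variable $Y_m$. Then $(\partial R/\partial Y_m)(u_0,\dots,u_m)\ne0$, which is the non-degeneracy condition of~\cite{GKSS19}. Differentiating the relation in $t$ gives $u_{m+1}\in K(u_0,\dots,u_m)$. So this field, of transcendence degree $m$ over $K$, is closed under $d/dt$ and contains every $u_i$. Taylor's formula now takes the place of interpolation.
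\end{remark}

\subsection{Derandomization for formulas and branching programs}

The intervals are supplied by a greedy partition. It is used only in the analysis, so the generator does not depend on the formula.

\begin{lemma}\label{lem:partition}
Give the elements of $[n]$ positive weights with sum at most $W$, and let $T>0$. Then $[n]$ has a partition into at most $2W/T+1$ intervals, each of which is a singleton or has weight at most $T$.
\end{lemma}

\begin{proof}
Scan from left to right. Begin a new interval whenever adding the next element would raise the weight of the current, nonempty interval above $T$. Every interval with two or more elements has weight at most $T$. Any two consecutive intervals together weigh more than $T$, so there are at most $W/T$ disjoint consecutive pairs.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:formulas}]
Let $f\ne0$ have a formula of size at most $s$, in which $x_i$ labels $s_i$ leaves. Apply Lemma~\ref{lem:partition} with weights $1+s_i$, with $W=2s$ and with $T=\lceil\sqrt s\rceil$. There are at most $B=4T+1$ intervals. For an interval $I$ of weight at most $T$, Lemma~\ref{lem:kal} gives
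\[
|I|+\td_I(f)\le|I|+8\sum_{i\in I}s_i+1\le8\sum_{i\in I}(1+s_i)\le8T .
\]
By Theorem~\ref{thm:main} with $\ell=8T$, we have $f\circ\Gen_{\ell,B}\ne0$. The seed length is $16T+2$.

Since $\deg f\le s$, the composition has degree at most $s\ell n$. By Fact~\ref{fact:grid}, the image under $\Gen_{\ell,B}$ of a grid of side $s\ell n+1$ is a hitting set. Its size is at most $(s\ell n+1)^{16T+2}=2^{O(\sqrt s\log s)}$.

It remains to check explicitness. In characteristic zero, take $\gamma=2$, $\beta_c=c$ and a grid of consecutive integers. All coordinates are then rational numbers with $\poly(s)$ bits. In positive characteristic, use the smallest finite field of that characteristic with more than $s\ell n+\ell^2$ elements. Fewer than $\ell^2$ of its elements have order below $\ell$, so $\gamma$ can be found by search.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:det}]
By Lemma~\ref{lem:det}, it suffices to treat a nonzero symbolic determinant $f$ of size at most $s$, and we have $\deg f\le s$. Apply Lemma~\ref{lem:partition} with weights $1+\rank A_i$, with $W=2s$ and with $T=\lceil s^{1/3}\rceil$. There are at most $B=4T^2+1$ intervals. For an interval $I$ of weight at most $T$, put $\rho=\sum_{i\in I}\rank A_i$. Then
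\[
|I|+\td_I(f)\le|I|+\rho^2+1\le(|I|+\rho)^2+1\le T^2+1 .
\]
Theorem~\ref{thm:main} applies with $\ell=T^2+1$, and the seed length is $9T^2+3$. The hitting set is obtained as before.
\end{proof}

For a polynomial $f$ in the border of either class, choose the partition from the computation of $f+\varepsilon g$ over $\F(\varepsilon)$. By Lemma~\ref{lem:border}, the same bounds on $\td_I$ and on the degree hold for $f$. So the same hitting sets work.

\subsection{Hitting sets for general circuits}\label{sec:circuits}

In this subsection $\F$ has characteristic zero. The main step is a bound on Newton polytopes.

\begin{lemma}\label{lem:vertices}
If a nonzero $f\in\F[x_1,\dots,x_n]$ is computed by a division-free circuit with $s$ multiplication gates, then $\Newt(f)$ has at most $2^{9s+n+3}$ vertices.
\end{lemma}

\begin{proof}
Choose $u\in\Z^n$ such that $\ip u\alpha$ takes distinct values on the vertices $\alpha$. Let $\theta_i=x_i\,\partial/\partial x_i$ and $\theta=\sum_iu_i\theta_i$, and put
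\[
g=\frac{\theta f}{f},\qquad\Psi=(g,\theta_1g,\dots,\theta_ng).
\]
The map $\Psi$ is a morphism on $U=\{\x:x_1\cdots x_nf(\x)\ne0\}$. Let $Y$ be the Zariski closure of $\Psi(U)$, and let $\mathcal L$ be the line $\{(c,0,\dots,0):c\in\F\}$.

\medskip\noindent\emph{The degree of $Y$.}
Alongside each gate $h$ of the circuit, compute $\theta h$. This is free at inputs and linear gates. At a product gate, the pair $(h,\theta h)$ costs three multiplications. So $g$ costs at most $3s+1$ nonscalar operations, and by Fact~\ref{fact:bs}, $\Psi$ costs at most $9s+3+n$. By Fact~\ref{fact:deg}, either $\mathcal L\subseteq Y$ or $|Y\cap\mathcal L|\le2^{9s+n+3}$.

\medskip\noindent\emph{Every vertex gives a point of $Y\cap\mathcal L$.}
For a vertex $\alpha$, choose $w\in\Z^n$ such that $\alpha$ is the unique minimizer of $\ip w\cdot$ on $\Newt(f)$. The operator $\theta_i$ multiplies the monomial $\x^e$ by $e_i$. Hence, at $\x=(t^{w_1},\dots,t^{w_n})$, we have $f\neq0$ and
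\[
\frac{\theta_if}{f}=\alpha_i+O(t),\qquad
\frac{\theta f}{f}=\ip u\alpha+O(t),\qquad
\frac{\theta_i\theta f}{f}=\alpha_i\ip u\alpha+O(t).
\]
It follows that
\[
\theta_ig=\frac{\theta_i\theta f}{f}-\frac{\theta f}{f}\cdot\frac{\theta_if}{f}=O(t).
\]
Every polynomial that vanishes on $Y$ vanishes on the curve $\Psi(t^{w_1},\dots,t^{w_n})$, and hence at its value for $t=0$. Thus $(\ip u\alpha,0,\dots,0)\in Y$. These points are distinct for distinct vertices.

\medskip\noindent\emph{The line $\mathcal L$ is not contained in $Y$.}
Suppose it is. Let $c$ be an indeterminate, and let $K$ be the algebraic closure of $\F(c)$. The polynomial relations over $K$ among the coordinates of $\Psi$ are spanned by the relations over $\F$. So $(c,0,\dots,0)$ lies in the closure of the image of $\Psi$ over $K$. By Fact~\ref{fact:curve}, there are nonzero $\xi_1,\dots,\xi_n\in K((t))$ with $f(\xi)\ne0$ and
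\[
g(\xi)=c+O(t),\qquad(\theta_ig)(\xi)=O(t)\quad\text{for all }i.
\]
In characteristic zero, $d/dc$ extends to a derivation $\delta$ of $K$. Extend it to $K((t))$ coefficient by coefficient. Write $\xi_i=t^{e_i}v_i$ with $v_i$ a unit of $K[[t]]$. Then $\delta\xi_i/\xi_i=\delta v_i/v_i\in K[[t]]$. Since $g$ has coefficients in $\F$, the chain rule gives
\[
1+O(t)=\delta\big(g(\xi)\big)=\sum_{i=1}^n(\theta_ig)(\xi)\cdot\frac{\delta\xi_i}{\xi_i}=O(t),
\]
which is a contradiction. The three steps together prove the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:circuits}]
Put $N=2^{9s+n+3}$, $r=\lceil2\log_2N/\log_2q\rceil$ and $D=2^s+1$. Let $\Pi$ be the set of the first $qn(s+1)$ primes, and let $(L_\pi)_{\pi\in\Pi}$ be the Lagrange basis for the points of $\Pi$. Define
\[
G_i(y_1,\dots,y_r,z_1,\dots,z_r)=\prod_{j=1}^r\ \sum_{\pi\in\Pi}L_\pi(y_j)\,z_j^{\,(D^{i-1}\bmod\pi)}\qquad(i\in[n]).
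\]
This generator is explicit, and it has the stated seed length and degree.

Let $f\ne0$ be computed with at most $s$ multiplications, so that $\deg f<D$. The map $\kappa(\alpha)=\sum_i\alpha_iD^{i-1}$ is injective on the exponent vectors of $f$, with values in $[0,2^{n(s+1)})$. So for distinct vertices $\alpha,\alpha'$, fewer than $n(s+1)$ primes divide $\kappa(\alpha)-\kappa(\alpha')$. The probability that $r$ independent uniform elements of $\Pi$ all divide it is at most $q^{-r}\le N^{-2}$. By Lemma~\ref{lem:vertices}, there are fewer than $N^2$ pairs of vertices. Hence there exist $\pi_1,\dots,\pi_r\in\Pi$ such that any two vertices have different values of $\kappa$ modulo some $\pi_j$.

Let $w_j=(D^{i-1}\bmod\pi_j)_{i\in[n]}$. Since $\ip{w_j}\alpha\equiv\kappa(\alpha)\pmod{\pi_j}$, the weight tuples $(\ip{w_1}\alpha,\dots,\ip{w_r}\alpha)$ of the vertices are distinct. The points of $\Newt(f)$ with lexicographically least weight tuple form a face. All vertices of this face have the same tuple, so the face is a single vertex $\alpha$. Setting $y_j=\pi_j$ for all $j$ maps each monomial $\x^e$ to $\prod_jz_j^{\ip{w_j}e}$. No other monomial of $f$ has the same image as $\x^\alpha$, so $f\circ G\ne0$.

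For the hitting set, take $q=N^2$. Then $r=1$, and $f\circ G$ is a bivariate polynomial of degree $2^{O(n+s)}$. Fact~\ref{fact:grid}, with a grid of consecutive integers, gives a hitting set of size $2^{O(n+s)}$. It can be listed in time $2^{O(n+s)}$.
\end{proof}

\section{Open Problems}

\begin{itemize}
\item The hitting sets of Theorem~\ref{thm:formulas} have size $2^{O(\sqrt s\log s)}$. Can this be reduced to $2^{O(\sqrt s)}$?
\item Theorem~\ref{thm:det} counts occurrences of variables. Quadratic lower bounds are also known for the number of vertices of an ABP~\cite{CKSV22} and for the dimension of a symbolic determinant~\cite{KV26}. Do they have counterparts for hitting sets?
\item The proof of Lemma~\ref{lem:vertices} uses characteristic zero twice: to distinguish the values $\ip u\alpha$ and to extend the derivation. Does Theorem~\ref{thm:circuits} hold over every field?
\item Our hitting sets for formulas are not invariant under linear changes of variables. Is there a subexponential hitting set for the polynomials $f(A\x)$, where $f$ has a formula of size $n^{2-\epsilon}$ and $A$ is invertible?
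\end{itemize}

\end{document}
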